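\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}

\title{The connectivity of finite $H$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first nonzero homotopy group of a noncontractible finite $H$-space lies in dimension $1$, $3$, or $7$. Nothing is assumed about the multiplication or about torsion in homology.
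\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a finite $H$-space, that is, a connected space with a unital multiplication and the homotopy type of a finite CW-complex. If $X$ is a sphere, its dimension is $1$, $3$, or $7$ by Adams's theorem \cite{Ad60}. If $X$ is a noncontractible loop space, then $\pi_1X$ or $\pi_3X$ is nonzero \cite{Cl63}. For general $X$, Browder showed that the first nonzero homotopy group has odd dimension \cite{Br61}, and it is an old question whether this dimension is always on Adams's list. We show that it is.

\begin{thm}\label{main}
The first nonzero homotopy group of a noncontractible finite $H$-space lies in dimension $1$, $3$, or $7$. In particular, every $7$-connected finite $H$-space is contractible.
\end{thm}

The theorem was known under hypotheses on the multiplication. Thomas \cite{Th} obtained the list $1,3,7,15$ when $H^*(X;\F_2)$ is primitively generated. Lin \cite{Li87} extended this to all $X$ whose Pontryagin ring $H_*(X;\F_2)$ is associative. Under the same hypothesis, dimension $15$ was excluded by work of Lin--Williams, Lin, and Jeanneret--Lin \cite{LW,Li93,JL}; see also \cite{Je}. This is the closest earlier result. Associativity is used there to control the coproduct of $H^*(X;\F_2)$, and we know of no published bound on the connectivity of an arbitrary finite $H$-space. Our proof does not use the associative case. It does rest on the loop space theorem of Lin and Kane, which holds for every multiplication.

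We work with the ring $H_*(\Omega X;\F_2)$, which is associative and commutative in any case. It is concentrated in even dimensions. A class of dimension $2m$ will be said to have \emph{degree} $m$ and \emph{weight} $m+1$. Let $M$ be the module of indecomposables and $M_n$ its part of weight $n$. Thus the sphere $S^{2n-1}$ has one generator, of weight $n$.

The proof falls into four steps, in all of which $X$ is a simply connected finite $H$-space. The first two are carried out in Section~\ref{steenrod}. For associative homology they are closely related to results in \cite{Li87}.

\begin{thm}\label{squares}
Every primitive class in $H^{4k}(\Omega X;\F_2)$ is the square of a primitive class.
\end{thm}

\begin{thm}\label{digits}
If $M_2=M_4=0$, then the degree of every nonzero class in $M$ has at least three ones in its binary expansion.
\end{thm}

These theorems leave gaps in $M$ just above each power of $2$. In Section~\ref{top} we exploit the gaps by means of Adams operations and prove:

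\begin{thm}\label{sparse}
If $M_2=M_4=0$, then $M$ is concentrated in the weights $2^j$ and $2^j+4$ with $j\ge3$.
\end{thm}

\begin{thm}\label{zero}
If $M$ is concentrated in the weights $2^j$ and $2^j+4$ with $j\ge 3$, then $M=0$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $X$ simply connected. Then $H_*(\Omega X;\Z)$ is torsion-free \cite{Li78,Ka86}. By the Hurewicz theorem, $M\ne0$, and the first nonzero homotopy group of $X$ has dimension $2n-1$, where $n\geq 2$ is the least weight of $M$. Theorem~\ref{squares} excludes $n=3$. Theorems~\ref{sparse} and~\ref{zero} exclude $n\ge5$.
\end{proof}

Several of our methods have classical sources. Playing an infinite sequence of classes against the finiteness of $X$ is Browder's method of implications \cite{Br61}. Thomas applied it to the projective plane, and Kane \cite{Ka86} to the higher Milnor primitives. Replacing the projective plane by the homotopy commutativity of $\Omega X$ is the idea behind the $c$-invariants in \cite{Li87}. Our use of $K$-theory descends from \cite{AA,At,Hu}.

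The tools are set up in Sections~\ref{loop}, \ref{hopf}, and~\ref{adams}. One configuration of generators needs a power operation in complex cobordism and is treated by itself in Section~\ref{eight}.

\section{The homology of the loop space}\label{loop}

From now on $X$ is a simply connected finite $H$-space and $Y=\Omega X$. Homology has coefficients in $\F_2$ unless others are shown, and all other theories are localized at $2$. Put $H=H_*Y$ and let $I$ be its augmentation ideal, so $M=I/I^2$. Let $W\subset M$ be the kernel of the suspension $\sigma\colon M\to H_*X$, and put $N=M/W$.

We use Kane's theorem \cite{Ka86} that $H^*X$ has no indecomposables of even dimension. For standard facts on Hopf algebras see \cite{MM}.

We also need the multiplicative bar filtration \cite{Cl65}. Make the unit of $X$ strict. The spaces of maps $\Delta^s\to X$ sending all vertices to the base point form a simplicial $H$-space with realization equivalent to $X$. Its skeleta $B_s$ satisfy
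\[
B_1\simeq\Sigma Y,\qquad B_s/B_{s-1}\simeq\Sigma^sY^{\wedge s},
\]
and the multiplication restricts to maps $B_s\times B_t\to B_{s+t}$. The associated $E^1$-term is the bar complex $(I^{\otimes s},d)$ with the shuffle product.

\begin{lemma}\label{basic}
\begin{enumerate}
\item $H$ is concentrated in even dimensions, and $M$ is finite.
\item Suppose $W_n\neq0$, and let $2^i$ be the largest power of $2$ dividing $n$. Then $1<2^i<n$, and $M_l\ne0$ for the odd number $l=(n-2^i)/2+1$. Here $l\le n/2$, and $l>2^j$ if $n>2^{j+1}$.
\item As an algebra, $H$ is a tensor product of polynomial and exterior algebras.
\item The kernel $W'$ of $M\to H_*B_4$ lies in weights $\equiv2\pmod4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The arguments are of a standard kind; compare \cite{Br63,Ka75}. By the theorems of Borel and Kane, $H^*X$ is a tensor product of truncated polynomial algebras on odd-dimensional generators. Hence $\Tor_{H^*X}(\F_2,\F_2)$ is even, and the Eilenberg--Moore spectral sequence \cite{Sm} collapses. Its primitives are the suspensions of the generators and the transpotences of the generators of height at least $4$. This proves (1), and shows that $\sigma^*$ is injective on indecomposables.

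It also shows that if $W_n\ne0$, then some generator $x$ has height $2^{i+1}\ge4$ and $n=2^i\dim x$. Let $J$ be the augmentation ideal of $H^*X$. For odd-dimensional $y$ put $\phi y=\Sq^{\dim y-1}y$, so that $\Sq^1\phi y=y^2$. For $q$ a power of $2$, we claim that $y^{2q}\notin J^{2q+1}$ implies $(\phi y)^q\notin J^{q+1}$. Otherwise $\phi y=y'+y''$, where $y''\in J^3$ and $y'$ is a sum of generators of height at most $q$. Then $(\Sq^1y')^q=\Sq^q(y'^q)=0$, so $y^{2q}=(\Sq^1y'')^q\in J^{3q}$, a contradiction. Thus $\phi^ix$ is indecomposable. It has dimension $2l-1$, which proves (2).

For (3), consider the spectral sequence of Hopf algebras $\Ext_H(\F_2,\F_2)\Rightarrow H^*X$. Its $E_2$-term is a tensor product of exterior and polynomial algebras on primitives of filtration $1$ and $2$. The generators of filtration $2$ correspond to Borel generators of $H$ of finite height at least $4$. Odd-dimensional primitives lie in filtration $1$, so even-dimensional primitives are cycles. A differential therefore sends classes of filtration $1$ to $2^i$th powers of polynomial generators. Its homology is again generated by primitives of filtration at most $2$, with those polynomial factors truncated. The argument repeats on each page. Hence a generator of filtration $2$ would survive to an even-dimensional indecomposable of $H^*X$, and there are none.

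In the homology spectral sequence $d^2=0$ by parity, so $W'$ is the image of $d^3$ in filtration $1$. Only indecomposables of filtration $4$ contribute to it. These are divided powers $\gamma_4(\sigma u)$, of dimension $\equiv4\pmod8$. This gives (4).
\end{proof}

Write $P^i=\Sq^{2i}$, acting on homology from the right. On $H$ these operations satisfy the Adem relations of the $\Sq^i$. In the Milnor basis \cite{Mi} of the algebra they generate, put
\[
Q_s=P(0,\dots,0,1),\qquad R_s=P(0,\dots,0,2)\qquad(s\text{ zeros}).
\]
Their degrees are $2^{s+1}-1$ and $2^{s+2}-2$. The $Q_s$ are commuting derivations of square zero. The reduced coproduct of $R_s$ is $Q_s\otimes Q_s$, and $R_s^2=0$ for $s\ge1$. We use two more facts: $P^n$ lies in the right ideal generated by $P^1,P^2,\dots,P^{2^r}$ if $2^{r+1}\nmid n$, and $P^{2^r}P^{2^r}$ lies in the right ideal generated by the $P^{2^i}$ with $i<r$.

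The Verschiebung $V$ is $P^m$ on classes of degree $2m$ and zero in odd degrees. Theorem~\ref{squares} says that $V$ is injective on $M$ in even degrees. A class of odd degree in $M$ has a unique primitive representative, and a decomposable primitive is a square. If $H$ has a nonzero primitive of degree $m$, then $M$ is nonzero in some degree $m/2^k$.

Let $M^\Z$ be the module of indecomposables of the torsion-free ring $H_*(Y;\Z_{(2)})$. By Lemma~\ref{basic}(3) the relations of this ring have even degree. Hence \emph{$M^\Z$ is torsion-free in even weights}.

\begin{lemma}\label{half}
Let $u\in H_*(Y;\Z_{(2)})$ have positive degree and $u^2=2a$. Then $Va=u$ in $M$.
\end{lemma}

\begin{proof}
Let $\zeta$ be an integral lift of a primitive cohomology class of the same degree as $u$. It is even on decomposables. Expanding $(\Delta u)^2$ therefore gives $2\pr a{\zeta^2}=\pr{(\Delta u)^2}{\zeta\otimes\zeta}\equiv2\pr u\zeta^2\pmod4$.
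\end{proof}

\section{The Hopf construction on the bar filtration}\label{hopf}

For $2\le s\le\infty$ let $C_s$ be the mapping cone of the Hopf construction $\Sigma(B_1\wedge B_1)\to\Sigma B_s$ of the multiplication, and put $C=C_2$. A class of dimension $2n$ on $C_s$ has weight $n$. This agrees with the earlier convention under $\Sigma^2Y\subset C$. We write $\Gamma^2$ for symmetric tensors. They are spanned by the elements $t\otimes t$ and $[t,t']=t\otimes t'+t'\otimes t$, and weights add under $\otimes$.

\begin{prop}\label{extension}
Let $h$ be $H\F_2$, $H\Z_{(2)}$, $ku$, or $MU$, and put $I_h=\tilde h_*Y$. There is a natural exact sequence
\[
0\to I_h/I_h^2\to\tilde h_{\ev}(C)\xrightarrow{\ \partial\ }\Gamma^2I_h\to0.
\]
The odd-dimensional integral homology of $C$ is torsion-free.
\end{prop}

\begin{proof}
The odd and even parts of $\tilde h_*B_2$ are the cokernel and kernel of the product $I_h\otimes I_h\to I_h$. The Hopf construction sends $t\otimes t'$ to the shuffle product $\pm(t\otimes t'-t'\otimes t)$. This gives the sequence, and embeds $h_{\mathrm{odd}}(C)$ in the symmetric square of $I_h$.
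\end{proof}

Put $E=\tilde H_{\ev}(C)$. It is in the image of $MU_*C$, so the odd Steenrod squares vanish on it and the $P^i$ again satisfy the Adem relations. The cup product in the mapping cone of a Hopf construction is given, in any multiplicative theory, by
\begin{equation}\label{cup}
\pr e{\xi\xi'}=\pm\pr{\partial e}{\xi\otimes\xi'},
\end{equation}
where on the right the classes are restricted to $\Sigma^2Y$ \cite{BS}.

Define $V=P^{l-1}$ on $E_{2l-1}$. By instability $\partial V=0$, so $V$ takes values in $M_l$. We have
\begin{equation}\label{VP}
V(eP^{2i})=(Ve)P^i.
\end{equation}
If $\partial e=t\otimes t$, where $t$ has weight $n$, then for $s\ge1$
\begin{gather}
eP^n=t,\qquad V(eQ_s)=tQ_{s-1},\label{unstable}\\
eR_sP^{l-2}=tR_{s-1}+eQ_{s+1}P^{l-3},\label{unstableR}
\end{gather}
where $l$ is the weight of $tR_{s-1}$. By \eqref{cup}, these formulas are dual to the following identities for a cohomology class $\xi$ of weight $l$:
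\begin{gather*}
P^{2i}P^{l-1}\xi=P^{l+i-1}P^i\xi,\qquad P^l\xi=\xi^2,\qquad Q_sP^{l-1}\xi=(Q_{s-1}\xi)^2,\\
R_sP^{l-2}\xi=(R_{s-1}\xi)^2+Q_{s+1}P^{l-3}\xi.
\end{gather*}
One checks these on a product of $l$ classes of weight one.

We next construct preferred lifts of tensors that involve a decomposable class. Let $\mathcal B=\bigoplus_{s\ge1}I^{\otimes s}$ be the reduced bar complex and put
\[
\Xi=(\mathcal B\otimes\mathcal B)_3/d(\mathcal B\otimes\mathcal B)_4 .
\]
There are maps $d\colon\Xi\to I\otimes I$ and $\pi\colon\Xi\to M^{\otimes3}\oplus M^{\otimes3}$, the second being reduction modulo decomposables. For $w\in I\otimes I$ and $t\in I$ put $\{w,t\}=w\otimes t+t\otimes w\in\Xi$. Then
\[
d\{w,t\}=[dw,t],\qquad d(w\otimes dw)=dw\otimes dw,\qquad \pi(w\otimes dw)=0 .
\]
Note that the image of $E$ in $H_*C_4$ is $E/W'$.

\begin{lemma}\label{rho}
There is a map $\rho\colon\Xi\to H_*C_4$, commuting with the $P^i$, such that $\partial\rho=d$. Moreover:
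\begin{enumerate}
\item $\rho\{w,t\}$ and $\rho(w\otimes dw)$ lie in $E/W'$.
\item If $d\omega=0$ and $\pi\omega=0$, then $\omega=0$.
\item The map $w\otimes t\mapsto\rho\{w,t\}$ lifts to a map $\rho_0\colon I^{\otimes3}\to E$ which commutes with the $P^i$ and satisfies $V\rho_0=0$.
\item If $dw=0$, so that $w\in H_*B_2$, then $\rho\{w,t\}$ is the image of the commutator $w\cdot\sigma t+\sigma t\cdot w\in H_*B_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_r=\bigcup_{s+t\le r}B_s\wedge B_t$. Subtracting the two projections from the multiplication gives compatible stable maps $K_r\to B_r$. On cofibers they induce $\Sigma K_4/K_2\to C_4$. Since $H_{\mathrm{odd}}(K_4/K_2)=\Xi$, this defines $\rho$, and (4) follows.

A class $\rho(\omega)$ comes from $E$ when it vanishes in $H_*(C_4/C)$, that is, when the shuffle product of $\omega$ is a boundary in $\mathcal B$. For $\{w,t\}$ this product is zero. For $w\otimes dw$ it is $d\gamma_2(w)$, where $\gamma_2(w)$ is the reduction of half the shuffle square of an integral lift of $w$. This proves (1).

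The kernel of $d$ on $\Xi$ is $(\Tor_2^H\otimes M)\oplus(M\otimes\Tor_2^H)$, where $\Tor_2^H=\Tor_2^H(\F_2,\F_2)$. By Lemma~\ref{basic}(3), $\Tor^H_2$ injects into $M\otimes M$. This proves (2).

The element $\{w,t\}$ is defined on $K_3/K_2$, and its image in $H_*C_3$ comes from $E$. Since $C_3/C$ has even homology, $E$ injects into $H_*C_3$. This defines $\rho_0$. An element of $I^{\otimes3}$ mapping to weight $2l-1$ has degree $2l-3$, so $P^{l-1}$ annihilates it.
\end{proof}

\section{Steenrod connections without associativity}\label{steenrod}

This section contains the proofs of Theorems~\ref{squares} and~\ref{digits}. Each argument starts from a generator $t$ annihilated by some operations, lifts $t\otimes t$ to $E$, and finds a generator of larger weight with the same property.

\subsection{Generators of odd weight}

\begin{prop}\label{Qs}
Let $Z_s$ be the set of $u\in M$ with $(V^iu)Q_s=0$ for all $i\ge0$. Then $Z_s$ contains no nonzero class of even degree $m\ge2^{s+1}$.
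\end{prop}

\begin{proof}
We use induction on $s$. Let $u$ be a counterexample of maximal degree $m$.

We first represent $u$ by a class with $uQ_s\in I^3$. Let $\Lambda$ be the quotient of $H$ by the ideal generated by the squares of elements of $I$. Its primitives inject into $M$, and its dual is the restricted enveloping algebra of $M^*$. So $\Lambda$ has a sub-Hopf algebra whose generators represent the nonzero $V^iu$. By induction on degree these generators are $Q_s$-cycles. Indeed, if the lower ones are, then $Q_s$ of the next is primitive and zero in $M$, hence zero. Lift the top generator to $u\in I$. Then $uQ_s$ has odd degree and lies in the ideal generated by squares, so it lies in $I^3$.

Choose $w\in I^2\otimes I$ with $dw=uQ_s$, and $e\in E$ with $\partial e=u\otimes u$. Then
\[
u_1=eQ_s+\rho_0(w\otimes u)
\]
lies in $M$ and has even degree $2m+2-2^{s+1}>m$. In $H_*C_4$ we have $u_1Q_s=\rho(\{w,u\}Q_s)$, which vanishes by Lemma~\ref{rho}(2). The weight of $u_1Q_s$ is divisible by $4$, so $u_1Q_s=0$ in $M$ by Lemma~\ref{basic}(4).

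If $s=0$, then $Vu_1=eP^1P^m=eP^{m+1}=u$. If $s\ge1$, then $Vu_1=uQ_{s-1}$ by \eqref{unstable}, and this class has odd degree. It is nonzero. For the identity $Q_sP^{l-1}\xi=(Q_{s-1}\xi)^2$ shows that $(V^iu)Q_{s-1}=0$ for $i\ge1$, while $u\notin Z_{s-1}$ by induction. In both cases $u_1$ is a nonzero element of $Z_s$, contrary to the choice of $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{squares}]
Let $u\in M$ be a nonzero class of least even degree $m$ with $Vu=0$. By \eqref{VP} and minimality, $uP^{2i}=0$ for $i>0$. Choose $s$ with $2^{s+1}\le m<2^{s+2}$. Then $uP^{2^{s+1}-1}=0$, either by instability or because it equals $Vu$. Since
\[
Q_s=P^{2^{s+1}-1}+\sum_{i<s}P^{2^{s+1}-2^{i+1}}Q_i,
\]
we get $u\in Z_s$, contrary to Proposition~\ref{Qs}.
\end{proof}

\begin{corollary}\label{oddcor}
\begin{enumerate}
\item Operations of odd degree vanish on classes of even weight in $M$.
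\item If $0\neq a\in M$ has degree $2^km_0$ with $k\ge1$ and $m_0$ odd, then $aP^{2^{k-1}}\ne0$. If $a$ has degree greater than $2^j$, then $aP^{2^{k-1}}$ has degree at least $2^j$.
\end{enumerate}
\end{corollary}

\begin{proof}
Operations of odd degree annihilate squares in cohomology. So their images in $M$ are annihilated by $V$, which gives (1). For (2), we have $V^{k-1}(aP^{2^{k-1}})=(V^{k-1}a)P^1$, and applying $P^{m_0-1}$ to this class gives $V^ka\ne0$. The assertion on degrees is arithmetic.
\end{proof}

\subsection{Generators of even weight}

Let $\alpha(m)$ be the number of ones in the binary expansion of $m$.

\begin{lemma}\label{minimal}
Suppose that $M$ vanishes in all degrees $m$ with $\alpha(m)<a$. Let $0\ne t\in M_n$, where $\alpha(n-1)=a$ and $n=2^r(2k+1)$ with $r,k\ge1$. Then $tP^{2^r}\ne0$.
\end{lemma}

\begin{proof}
Take a counterexample of maximal weight and represent it by a primitive $t$. For $i<r$ the primitive $tP^{2^i}$ has a degree with $\alpha=a-1$, so it is zero. The primitive $tP^{2^r}$ is decomposable of odd degree, so it is zero too. If $\partial e=t\otimes t$, it follows that $t_i=eP^{2^i}$ lies in $M$ for $i\le r$.

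Since $eP^n=t$, some $t_i$ is nonzero. For the least such $i$ we have $t_iP^{2^i}=eP^{2^i}P^{2^i}=0$. Corollary~\ref{oddcor}(2) shows that $i\ge1$. The degree $2n-1-2^i$ of $t_i$ has $\alpha=a$, so $t_i$ is a counterexample of larger weight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{digits}]
By Theorem~\ref{squares} and $M_2=0$, no degree of $M$ has $\alpha=1$. Call a nonzero $t\in M_n$ \emph{admissible} if $n=2^j+2$ with $j\ge2$, or if $n\equiv6\pmod8$ and $tP^{n/2-1}\ne0$. We claim that
\[
tR_s\ne0\quad\text{for admissible $t$ of weight $n>2^{s+2}$.}
\]
For $s=0$ we have $R_0=P^2$. If $n=2^j+2$, Lemma~\ref{minimal} applies. If $n\equiv 6\pmod 8$, then $P^{n/2-1}$ lies in the right ideal generated by $P^1$ and $P^2$, and $tP^1=0$.

Let $s\ge1$, assume the claim for $s-1$, and let $t$ be the primitive representative of a counterexample of maximal weight. Then $tR_s=0$ in $H$. By Corollary~\ref{oddcor}(1), $tQ_s=dw$ for some $w$. Likewise the primitive $tQ_{s+1}$ is a square $g^2$, with $g$ of odd degree. Let $\partial e=t\otimes t$. Then $\partial(eR_s)=dw\otimes dw$, so in $H_*C_4$
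\[
eR_s=t_1+\rho(w\otimes dw)
\]
for some $t_1\in M$ of weight $n_1=2n+2-2^{s+2}$. Note that $n_1>n$ and $n_1\equiv6\pmod8$. Since $R_s^2=0$, Lemmas~\ref{rho}(2) and~\ref{basic}(4) give $t_1R_s=0$.

The class $eQ_{s+1}+\rho_0(g\otimes g\otimes t)$ lies in $M$, and $V$ takes it to the class of $tQ_s$, which is zero. Hence it vanishes. Put $l=n_1/2+1$, a multiple of $4$. Then \eqref{unstableR} gives
\[
t_1P^{l-2}+tR_{s-1}=\rho\bigl((w\otimes dw)P^{l-2}+\{g\otimes g,t\}P^1P^{l-4}\bigr).
\]
Since $gP^1$ and $tP^1$ are decomposable, $\pi$ annihilates the argument of $\rho$. The same two lemmas show that $t_1P^{l-2}=tR_{s-1}\ne0$ in $M$. Thus $t_1$ is an admissible counterexample of larger weight. This proves the claim.

In particular $R_{j-2}\colon M_{2^j+2}\to M_4=0$ is injective for $j\ge2$. So $M$ vanishes in all degrees $2^j+1$ with $j\geq1$, and by Theorem~\ref{squares} in all degrees with $\alpha=2$.
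\end{proof}

Together with Lemma~\ref{minimal} we obtain the following, which will be used often without mention.

\begin{corollary}\label{gaps}
Let $M_2=M_4=0$. Then $M$ vanishes in weights below $8$. For $j\ge3$ it vanishes in the weights $2^j+1$, $2^j+2$, $2^j+3$, and $2^j+5$. Moreover $P^4$ is injective on $M_{2^j+4}$, and $P^2$ is injective on $M_{2^j+6}$.\qed
\end{corollary}

For weights with large $\alpha$ we will need just one step of the iteration.

\begin{lemma}\label{onestep}
Let $t\in M_n\setminus W_n$, where $n=2^r(2k+1)$. If $tP^{2^i}=0$ for all $i\le r$, then $N_{2n-2^i}\ne0$ for some $i\le r$.
\end{lemma}

\begin{proof}
Regard $N$ as a subspace of $H_*X$ and of $H_*C_\infty$. Put $N^0=N$, and let $N^{j+1}$ be spanned by the commutators of $N^j$ with the image of $\tilde H_{\ev}(B_2)$. By Lemma~\ref{rho} and the Cartan formula, this is a decreasing filtration of $N$ by submodules. It ends in zero, since commutators raise dimension. Choose $j$ with $\sigma t\in N^j\setminus N^{j+1}$.

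Suppose that all the groups $N_{2n-2^i}$ vanish, and let $\partial e=t\otimes t$. The hypothesis on $t$ then gives $eP^{2^i}=\rho(\omega_i)$ in $H_*C_\infty$, where $\omega_i$ is a sum of elements $\{w,t\}$, $\{w,dw'\}$, and $w\otimes dw$. Write $P^n=\sum_{i\le r}P^{2^i}a_i$ and put $\omega=\sum\omega_ia_i$. Then $\sigma t=\rho(\omega)$ and $d\omega=0$. Also $\pi\omega$ is a sum of elements $\pi\{w,t'\}$ with $t'$ in the submodule generated by $t$. By the proof of Lemma~\ref{rho}(2), $\omega$ is a sum of such $\{w,t'\}$ with $dw=0$. Lemma~\ref{rho}(4) now gives $\sigma t\in N^{j+1}$, a contradiction.
\end{proof}

\section{Adams operations}\label{adams}

Let $\I=\tilde K_0Y$, and let $\I_n$ be the image of $\widetilde{ku}_{2n-2}Y$, the classes of weight at most $n$. Let $\D_n\subset\I_n$ be spanned by the products of total degree at most $n-1$. Thus $\I_n=\I_{n-1}+\D_n$ if $M_n=0$.

Let $\E$ and $\E_n$ be the images of $\tilde K_0C$ and $\widetilde{ku}_{2n}C$ in $H_*(C;\QQ)$ under the Chern character. Let $L$ and $L_n$ be the images of $\I$ and $\I_n$ in $\E$. By Proposition~\ref{extension},
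\[
0\to L\to\E\xrightarrow{\ \partial\ }\Gamma^2\I\to0
\]
is exact in each filtration. The map $\I\to L$ annihilates all products.

A \emph{functional} is a homomorphism from $\E$ to the $2$-adic integers. It has \emph{weight $n$} if it vanishes on $\E_{n-1}$, and then it has a leading term $\bar x\in H^{2n}C$. Every homomorphism on $L/L_{n-1}$ extends to a functional of weight $n$. On finite skeleta, functionals are given by classes in $2$-adic $K$-cohomology.

Let $\psi^k$ act on rational classes of weight $n$ by $k^n$. For odd $k$ it preserves all the groups just defined. We abbreviate $\psi=\psi^5$, and recall that $\nu(5^i-1)=2+\nu(i)$, where $\nu$ is the $2$-adic valuation. On $\I$ we have $\psi^2=2\theta$, where $\theta$ is dual to the operation $\psi^2$ of $K^0Y$. So $\theta$ is multiplicative. Modulo $2$ it is dual to squaring, it halves degrees, and its leading term is $V$.

Since $\psi^2\xi\equiv\xi^2\pmod2$ in $K^0C$, the operation $\psi^2$ preserves $\E$, and \eqref{cup} gives
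\begin{equation}\label{frob}
\psi^2e\in t+2\E\ \text{ if }\partial e=t\otimes t,\qquad \psi^2e\in2\E\ \text{ if }\partial e=[t,t'].
\end{equation}

We use Adams's integrality theorem \cite{Ad61} in its homology form. For a $ku$-homology class $e$ of weight $n$ with mod $2$ reduction $\bar e$,
\begin{equation}\label{chern}
\ch e=\sum_{j\ge0}2^{-j}e_{(j)},
\end{equation}
where $e_{(j)}$ is an integral class of weight $n-j$ reducing to $\bar eP^j$. Replace the $e_{(j)}$ by $ku$-lifts, starting from the top. The corrections acquire an extra factor $2$, and we get the analogue of Atiyah's decomposition \cite{At}:
\begin{equation}\label{atiyah}
\psi^2e=\sum_{l\le n}2^{2l-n}e^{(l)},\qquad e^{(l)}\in\E_l\text{ a lift of }\bar eP^{n-l}.
\end{equation}

\subsection{Congruences modulo $4$}

\begin{lemma}\label{decomp}
Let $f\in\D_a$ and $t\in\I_b$. Then $[f,t]$ and $f\otimes f$ have lifts $e$, in $\E_{a+b}$ and $\E_{2a}$ respectively, with $\psi^2e\in4\E$.
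\end{lemma}

\begin{proof}
The construction of Lemma~\ref{rho} works for $ku$, with $\{w,t\}=w\otimes t-t\otimes w$. It gives a filtered map $\rho_0\colon\I^{\otimes3}\to\E$ with $\partial\rho_0(w\otimes t)=[dw,t]$. Rationally $\rho_0$ takes degree $m$ to weight $m+2$, so $\psi^2\rho_0=4\rho_0\theta^{\otimes3}$. This settles $[f,t]$.

Modulo the boundary of $w\otimes w$ we have $\{w,dw\}=2w\otimes dw$, and $\rho(w\otimes dw)$ comes from $ku_*C$ as before. The map $H_{\ev}(C;\QQ)\to H_*(C_4;\QQ)$ is injective, because $\sigma$ is rationally injective on indecomposables. Hence $\frac12\rho_0(w\otimes dw)$ lies in $\E$, in the required filtration, and lifts $dw\otimes dw$. Its image under $\psi^2$ is four times the corresponding element for $(\theta\otimes\theta)w$.
\end{proof}

\begin{lemma}\label{four}
Let $\xi$ be a functional vanishing on $L_{n-1}$.
\begin{enumerate}
\item If $e\in\E_{2n-i}$ with $i\geq 0$, then $\pr{\psi^2e}\xi$ is divisible by $2^{\min(i,2)}$.
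\item If $\xi$ is even on $L_n$, $b\in\I_n$, and $e\in\E_{2n}$ lifts $b\otimes b$, then $\pr{\psi^2e}\xi\equiv\pr b\xi\pmod4$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Gamma^2\I$ we have $\psi^2=4\theta\otimes\theta$. So we may change $\xi$ by any functional vanishing on $L$. Using a filtered splitting of $\partial$, we arrange that $\xi$ vanishes on $\E_{n-1}$, and in case (2) that it is even on $\E_n$. Now apply \eqref{atiyah} and \eqref{unstable}.
\end{proof}

\begin{prop}\label{obstruction}
Let $k\in\{5,25\}$, let $x$ be a functional of weight $n$, and let $b\in\I_r$ with $r>n$. Put $s=(\psi^k-k^r)b$, and suppose that
\begin{enumerate}
\item $x\circ(\psi^k-k^n)$ vanishes on $L_{r-1}$ and is even on $L_r$;
\item $s\in2\I_{r-1}+\D_{r-1}+\I_{2n-r-2}$ and $\pr sx\equiv2\pmod4$.
\end{enumerate}
Then $\pr{\theta U}x$ is odd for some $U\in L_{2r-1}$. In particular $M_l\ne0$ for some $l$ with $2n-1\le l\le2r-1$.
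\end{prop}

\begin{proof}
Let $G\in\E_{2r}$ lift $b\otimes b$, and put $G'=(\psi^k-k^{2r})G\in\E_{2r-1}$. By Lemma~\ref{four}(2),
\[
\pr{\psi^2G'}x\equiv\pr{\psi^2G}{x\circ(\psi^k-k^n)}\equiv\pr sx\equiv2\pmod4 .
\]
On the other hand, $\partial G'=k^r[b,s]+s\otimes s$. By (2) this is a combination of tensors of the following kinds: $2[t,t']$, $4t\otimes t$, the tensors of Lemma~\ref{decomp}, and tensors of weight at most $2n-2$. Each has a lift $e\in\E_{2r-1}$ with $\pr{\psi^2e}x\equiv0\pmod4$, by \eqref{frob} and Lemmas~\ref{decomp} and~\ref{four}(1). Subtracting these lifts from $G'$ leaves $U\in L_{2r-1}$ with $2\pr{\theta U}x\equiv2\pmod4$. By Lemma~\ref{four}(1), $U\notin L_{2n-2}$.
\end{proof}

\subsection{Existence of functionals}

If $X$ has torsion, a linear form on $M_n$ need not lift to $K$-theory. The following criterion will suffice.

\begin{lemma}\label{lift}
Let $n\ge2^j$ be even, and suppose that $M$ vanishes in the odd weights $l$ with $2^j<l\le n+1$. Then every linear form on $M_n$ is induced by a functional of weight $n$.
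\end{lemma}

\begin{proof}
Lift the polynomial and exterior generators of $H$ to $K_0Y$. This gives a presentation $K_0Y=\Z_{(2)}[y_i]/(g_i)$ with one relation $g_i$ for each exterior generator. It has degree $2\deg y_i$, and modulo $2$ its top-degree part is $y_i^2$. The group $\I/\I^2$ is presented by the linear parts of the $g_i$.

Let $g$ be a nonempty sum of distinct $g_i$, of degree $2m=2^km_0$ with $m_0$ odd. Modulo $2$ its top-degree part is $u^2$, where $u$ is a nonzero sum of variables. By Lemma~\ref{half} there is a nonzero $a\in M$ of degree $2m$. We claim that \emph{the linear part of $g$ modulo $2$ has degree at least $2m-2^{k-1}$}.

Let $k=1$. The relation $g=0$ reads $u^2=2a+b$ in $K_0Y$, where $a$ has degree $2m$ and $b$ consists of the terms of lower degree. Compare Chern characters in degree $2m-1$, modulo decomposables. By \eqref{chern}, the class of $b$ in $M$ is $aP^1$. This is nonzero by Corollary~\ref{oddcor}(2), as required.

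Let $k\ge2$. Lift $\theta$ to an endomorphism $\Theta$ of $\F_2[y_i]$ that preserves the augmentation ideal and halves degrees. Then $\Theta g=\sum p_ig_i$ with all terms of degree at most $m$. Since $Vu\neq0$ in $M$, the polynomial $\Theta g$ contains the square of a variable of degree $m/2$. So $g'=\sum p_i(0)g_i$ has degree $m$. Its linear part is that of $\Theta g$, whose degree is at most half that of the linear part of $g$. The claim follows by induction on $k$.

Now suppose $2m\ge n$. The existence of $a$ and the hypothesis give $2m\ge n+2$. If $k=1$, then $2m-2^{k-1}>n$. If $k\ge2$, Corollary~\ref{oddcor}(2) gives a generator of even degree $2m-2^{k-1}\ge2^j$, and the hypothesis again implies $2m-2^{k-1}>n$. Therefore the linear parts of the relations of degree at least $n$ remain independent modulo $2$ when the variables of weight at most $n$ are set to zero. The other relations involve only variables of weight less than $n$. So we may assign the value $0$ in weights less than $n$ and arbitrary values in weight $n$, and solve for the remaining variables.
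\end{proof}

\subsection{Consequences}

We record three applications of \eqref{chern}. First, let $n$ be even, and suppose that $M$ vanishes in the weights strictly between $n$ and $r$. For $b\in\I_r$ we then have $(\psi-5^r)b\in\I_n+\D_{r-1}$, and its class in $M_n^\Z$ is
\begin{equation}\label{step}
(5^n-5^r)\,2^{n-r}\,b_{(r-n)}.
\end{equation}
The coefficient is twice a unit if $r=n+2$, and a unit if $r=n+4$.

Second, let $n$ be even and suppose that $P^{r-n}\colon M_r\to M_n$ is nonzero. Apply to $\I_r$ the product of the $\psi-5^l$ over all $l$ with $n<l\le r$ and $M_l\ne0$. The result is integral in $M_n^\Z\otimes\QQ$, so as in \cite{AA}
\begin{equation}\label{count}
r-n\le\sum_{n<l\le r,\ M_l\ne0}\bigl(2+\nu(l-n)\bigr).
\end{equation}

Third, for every $r$,
\begin{equation}\label{three}
(\psi-1)\I_r\subset2\I_r+\I_{r-3}.
\end{equation}
Indeed, the components of $(\psi-5^r)b$ in weights $r-1$ and $r-2$ are even multiples of $b_{(1)}$ and $b_{(2)}$. Subtracting the same even multiple of a lift of $b_{(1)}$ leaves an even class in weight $r-2$, because $P^1P^1=0$.

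\begin{corollary}\label{cones}
Let $n\ge2^j+4$ be divisible by $4$, and suppose that $M$ vanishes in the odd weights $l$ with $2^j<l\le n+1$.
\begin{enumerate}
\item Let $b\in M_{n+2}$ with $bP^2\ne0$. Suppose that $M_{n-2}=0$ or that $b\in M_{n+3}P^1$. For every functional $x$ of weight $n$ with $\pr{bP^2}{\bar x}=1$, there is $U\in L_{2n+3}$ with $\pr{\theta U}x$ odd. In particular $M$ is nonzero in some weight in $[2n-1,2n+3]$.
\item Suppose that $P^4\colon M_{n+4}\to M_n$ is nonzero and that $M$ vanishes in the weights $n\pm1$, $n\pm2$, $n\pm3$, and $n-5$. Then $M$ is nonzero in some weight in $[2n-1,2n+7]$.
\end{enumerate}
\end{corollary}

\begin{proof}
The functionals needed exist by Lemma~\ref{lift}.

(1) We apply Proposition~\ref{obstruction} with $k=5$ and $r=n+2$. Its first condition and the congruence $\pr sx\equiv2$ follow from $L_{n+1}=L_n$ and \eqref{step}. It remains to find a lift $\tilde b$ of $b$ with
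\[
(\psi-5^r)\tilde b\in2\I+\D_{n-1}+\I_{n-4}.
\]
If $M_{n-2}=0$, any lift will do, by \eqref{three}. If $b=uP^1$, lift $u$ to $\tilde u\in\I_{n+3}$ and put $\tilde b=(1+\psi^{-1})\tilde u$. By \eqref{chern} this lifts $b$. By \eqref{three},
\[
(\psi-5^r)\tilde b\in2\I+(\psi^{-1}-1)\I_n.
\]
An element of $(\psi^{-1}-1)\I_n$ lies in $\I_{n-1}=\D_{n-1}+\I_{n-2}$, and its Chern character lies in odd weights. So its class in the torsion-free group $M^\Z_{n-2}$ is zero. Since $M_{n-3}=0$, it lies in $\D_{n-1}+\I_{n-4}$.

(2) Take $k=25$ and $r=n+4$. Choose $b\in\I_r$ and $x$ with $\pr{\bar bP^4}{\bar x}=1$. By \eqref{step}, $(\psi-5^r)b\in t+\D_{r-1}$, where $t\in\I_n$ lifts $\bar bP^4$. Since $P^1$ and $P^2$ vanish on $M_r$, so does $P^4P^4$. Hence \eqref{step} gives $(\psi-5^n)t\in2\I_{n-4}+\D_{n-1}+\I_{n-6}$. Now
\[
(\psi^{25}-25^r)b\in(5^n+5^r)t+(\psi-5^n)t+\D_{r-1},
\]
which verifies the second condition of the proposition. The first follows from $\psi^{25}-25^n=(\psi+5^n)(\psi-5^n)$, since $L_{r-1}=L_n$ and $(\psi-5^n)L_r\subset L_n+2L$.
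\end{proof}

\section{Generators of weight $2^j+8$}\label{eight}

In this section $M_2=M_4=0$ and $c=2^j$ with $j\ge4$. For $z\in\I_{c+8}$ we have $\theta z\in\I_{c/2+4}+2\I$. We write $\lambda(z)\in M_{c/2+4}$ for its leading term.

\begin{prop}\label{key}
Suppose that $M$ vanishes in all odd weights greater than $c$, in weight $c+6$, and in all weights in $[2c+5,2c+16]$. Let $z_0\in\I_{c+8}$ have nonzero class in $M_{c+8}$. Then $M_{c-1}\ne0$ and $\lambda(z_0)P^4P^2\ne0$.
\end{prop}

The proof occupies the rest of the section. Put $n=c+4$, and let $\bar z\in M_{n+4}$ be the class of $z_0$. The operation $P^4P^4$ vanishes on $M_{n+4}$, and $P^4$ is injective on $M_n$. So $P^4$ vanishes on $M_{n+4}$. By Lemma~\ref{basic}(2), $W_{n+4}=0$. Lemma~\ref{onestep} now shows that $\bar zP^8\ne0$.

By \eqref{step} there are $t\in\I_n$ and $y\in\I_c$ with
\begin{equation}\label{ty}
(\psi-5^{n+4})z_0\in2t+\D_{n+3}+\I_c,\qquad(\psi-5^n)t\in y+\D_{n-1}.
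\end{equation}
Comparing Chern characters in $M_c^\Z\otimes\QQ$, and using $\nu(5^8-1)=5$, we find
\begin{equation}\label{same}
\bar zP^8=\bar tP^4=\bar y\quad\text{in }M_c.
\end{equation}
Choose $\eta\in H^{2c}C$ with $\pr{\bar y}\eta=1$, and put $\bar x=P^4\eta$. Then $\pr{\bar t}{\bar x}=1$.

We will construct a second lift $z_8\in\I_c$ of $\bar y$. The difference between $z_8$ and $y$ will be the desired generator of weight $c-1$.

\subsection{A family of orientations}

Orient $ku$ with the $2$-typical formal group law $F$ whose logarithm is $\sum v^{2^i-1}s^{2^i}/2^i$, and let $\epsilon_0$ be the Euler class. Let $T$ be a variable of weight $1$, and define an orientation $\epsilon_T$ of $ku[T]$ by
\[
\epsilon_0=\epsilon_T+_FT\epsilon_T^2 .
\]
Let $F_T$ be its formal group law and $\phi_T\colon MU_*\to\Z_{(2)}[v,T]$ its genus. It sends an $MU$-homology class $e$ to $e_T=\sum T^ke_k$, and an $MU$-cohomology class $\xi$ to $\xi_T=\sum T^k\xi_k$. Here $e_k$ has weight $k$ less than $e$ and reduces to $\bar eP^k$. Dually, $\xi_k$ has weight $k$ more than $\xi$ and reduces to $\chi(P^k)\bar\xi$.

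The law $F_T$ is $2$-typical, so $\phi_T$ factors through $BP_*$. It is also additive modulo $(2,v)$. As $BP_*$ has no generators in dimensions $16$ and $18$, the genus maps $MU_{16}$ and $MU_{18}$ into $(2,v)^2$. We now set $v=1$ and write $[T^8]$ for the coefficient of $T^8$. Then
\begin{equation}\label{typical}
[T^8]\phi_T(MU_{16})\subset4\Z_{(2)},\qquad[T^8]\phi_T(MU_{18})\subset2\Z_{(2)}.
\end{equation}

For a finite complex $Z$ with torsion-free homology, let
\[
\Pi\colon MU^{2l}(Z)\to MU^{4l}(Z\times\mathbf{RP}^\infty)\subset MU^*(Z)[[\tau]]/[2](\tau)
\]
be the total power operation \cite{Qu}. It is multiplicative, it is additive modulo $[2](\tau)/\tau$, and it sends an Euler class to its product with its formal translate by $\tau$. Let $\tau_T\in\Z_2[[T]]$ be the nonzero $2$-torsion point of $F_T$. Then $\tau_T\equiv2\pmod4$. Applying the orientation $\epsilon_T$ and substituting $\tau_T$ for $\tau$, we obtain a ring homomorphism
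\[
\Pi_T\colon MU^{\ev}(Z)\to K^0(Z)\otimes\Z_2[[T]].
\]
By \eqref{typical}, for any $a_i\in MU_{16+2i}$,
\begin{equation}\label{vanish}
[T^8]\sum_{i\ge0}\tau_T^i\phi_T(a_i)\equiv0\pmod4 .
\end{equation}

The series $\epsilon_T(\epsilon_T+_{F_T}\tau_T)$ and $\psi^2\epsilon_0$ are both coordinates on the quotient of the formal group by its $2$-torsion \cite{Lu}. So the first equals $\kappa\,\psi^2\epsilon'$, for a unit $\kappa\in\Z_2[[T]]$ and an orientation $\epsilon'$. Modulo $2$ the two series are $\epsilon_T^2$ and $\epsilon_0^2$, whence
\begin{equation}\label{twist}
\kappa\equiv1,\qquad\epsilon'\equiv\epsilon_{T^2}\pmod2.
\end{equation}
Let $\phi'$ be the genus of $\epsilon'$, and let $\xi'=\sum T^k\xi'_k$ be the image of $\xi\in MU^{2l}(Z)$ under $\epsilon'$. Multiplicative operations that agree on the Euler class agree rationally. Therefore
\begin{equation}\label{power}
\Pi_T\xi=\kappa^l\psi^2\xi'.
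\end{equation}
For even $l$ we have $\kappa^l\equiv1\pmod4$. Taking for $Z$ a point and using \eqref{vanish}, we get
\begin{equation}\label{point}
[T^8]\phi'(MU_8)\subset4\Z_2.
\end{equation}

\subsection{The second lift}

Lift $z_0$ to $z\in MU_*Y$, and choose $G\in MU_*C$ with $\partial G=z\otimes z$. Then $G$ has weight $2n+8$. The integral homology of $C$ is torsion-free in dimensions at least $2n$, since $M$ has no odd weights there. Let $Z$ be a large skeleton of $C$ modulo its $(2n-1)$-skeleton. Then $Z$ has torsion-free homology, so $\bar x$ lifts to some $\xi\in MU^{2n}(Z)$. Put $x=\xi'_0$. In the range of weights that concerns us, this is a functional of weight $n$ with leading term $\bar x$.

\begin{lemma}\label{G8}
$\pr{\psi^2G_8}x\equiv2\pmod4$.
\end{lemma}

\begin{proof}
The pairing $\pr{G_T}{\Pi_T\xi}$ is a sum of the form \eqref{vanish}. So \eqref{power} gives
\[
\sum_{i=0}^8\pr{\psi^2G_i}{\xi'_{8-i}}\equiv0\pmod4.
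\]
For $k\ge1$ the functional $\xi'_k$ vanishes on $L_n=L_{n+3}$. By Lemma~\ref{four}(1), the terms with $2\le i\le7$ are zero modulo $4$. So is the term with $i=1$, because $\xi_7'$ is even by \eqref{twist}. Also by \eqref{twist}, $\xi_8'\equiv\xi_4\pmod2$. This functional is even on $L_{n+4}$, since all operations of degree $4$ vanish on $M_{n+4}$. By Lemma~\ref{four}(2), the term with $i=0$ is $\pr{z_0}{\xi'_8}$ modulo $4$. It remains to show that this number is $2$ modulo $4$.

Rationally, $z$ and $\xi$ pair only through the weights $n$ and $n+4$. So their pairing in $MU_8MU$ has the form $\eta_L\beta_1+\eta_R\beta_2$ with $\beta_1,\beta_2\in MU_8\otimes\QQ$, and
\[
\pr{z_0}{\xi'}=\phi_0(\beta_1)+\phi'(\beta_2),\qquad
\pr{(\psi-5^n)z_0}{\xi_0}=5^n(5^4-1)\phi_0(\beta_2).
\]
Since $\beta_1+\beta_2$ is integral, so is $\eta_R\beta_2-\eta_L\beta_2$. Thus $\beta_2$ defines an element of
\[
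\Ext^{1,8}_{MU_*MU}(MU_*,MU_*)\cong\Z/16 .
\]
This group is generated by the $e$-invariant $\beta$ of the Hopf map in $\pi_7^s$ \cite[Theorem~5.2.6]{Ra}. The number $16\phi_0(\beta)$ is odd. The number $[T^4]\phi_T(\beta)$ is odd as well, because the Hopf map is detected by $P^4$.

Write $\beta_2\in m\beta+MU_8$. By \eqref{ty}, $\pr{(\psi-5^n)z_0}{\xi_0}\equiv2\pmod4$, so $m\equiv2\pmod4$. The difference $\phi'(\beta)-\phi_0(\beta)$ is an integral polynomial in the coefficients of $\epsilon'$. So \eqref{twist} shows that $[T^8]\phi'(\beta)\equiv[T^4]\phi_T(\beta)\equiv1\pmod2$. With \eqref{point} we obtain $\pr{z_0}{\xi_8'}=[T^8]\phi'(\beta_2)\equiv2\pmod4$.
\end{proof}

By \eqref{same} there is $a\in\I_{c-1}$ with
\begin{equation}\label{defa}
z_8\in y+a+2\I_c+\D_c.
\end{equation}

\begin{lemma}\label{bracket}
If $e\in E_{2n-1}$ lifts $[\bar z,\bar a]$, then $\pr{Ve}{\bar x}=1$.
\end{lemma}

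\begin{proof}
By hypothesis $L_{2n+8}=L_{2n-4}$. So by Lemma~\ref{four}(1), the formula $\Phi(\partial e)=\pr{\psi^2e}x\bmod4$ defines a function $\Phi$ on tensors of weight at most $2n+8$. As in the proof of Proposition~\ref{obstruction}, it vanishes on the tensors of Lemma~\ref{decomp}, on those of weight at most $2n-2$, and on $2[t',t'']$ and $4t'\otimes t'$.

We have
\[
\partial G_8=[z_0,z_8]+[z_1,z_7]+[z_2,z_6]+[z_3,z_5]+z_4\otimes z_4.
\]
Here $z_1,z_2,z_3\in\I_n+\D_{n+3}$ and $z_5,z_6,z_7\in\I_{n-4}+\D_{n-1}$. Since $\bar zP^4=0$ in $M$, also $z_4\in2\I_n+\D_n+\I_{n-4}$. So Lemma~\ref{G8} gives $\Phi([z_0,z_8])=2$.

Next let $e'\in\E_{2n+4}$ lift $[z_0,t]$. The functional $x\circ(\psi-5^n)$ vanishes on $L_{n+3}$. By Lemma~\ref{four}(1), $\Phi$ therefore vanishes on
\[
\partial(\psi-5^{2n+4})e'=[(\psi-5^{n+4})z_0,\psi t]+5^{n+4}[z_0,(\psi-5^n)t].
\]
By \eqref{ty} this says that $\Phi([z_0,y])=0$. Hence $\Phi([z_0,a])=2$, and \eqref{atiyah} gives the assertion. The choice of $e$ is immaterial, since $M_{2n-1}=0$.
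\end{proof}

\begin{lemma}\label{Va}
$V\bar a=\lambda(z_0)P^4$ in $M_{c/2}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lift}, any linear form $\bar\zeta$ on $M_{c/2}$ is induced by a functional of weight $c/2$. Its restriction to $\I$ is $\zeta_0$ for some $\zeta\in MU^{c-2}Y$, because $Y$ is torsion-free. The pairing $\pr z{\zeta^2}$ lies in $MU_{18}$. So by \eqref{typical},
\[
0\equiv[T^8]\pr{z_T}{\zeta_T^2}\equiv\sum_{k=0}^4\pr{\theta z_{8-2k}}{\zeta_k}\pmod2.
\]
Modulo $2$, the class $\theta z_{8-2k}$ has weight at most $c/2+k$. So the $k$th term depends only on the leading term $\chi(P^k)\bar\zeta$ of $\zeta_k$, a linear form on $M_{c/2+k}$. It vanishes for $k=1,2,3$. For the same reason $\chi(P^4)\bar\zeta=P^4\bar\zeta$. Thus $\pr{\theta z_8}{\zeta_0}\equiv\pr{\lambda(z_0)P^4}{\bar\zeta}$.

In $L$ we have $\theta t\in L_{c/2+2}+2L=L_{c/2}+2L$. Hence $\theta y=(\psi-5^n)\theta t$ pairs evenly with $\zeta_0$. Now \eqref{defa} gives $\pr{\theta z_8}{\zeta_0}\equiv\pr{V\bar a}{\bar\zeta}$.
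\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
By Lemma~\ref{Va} and \eqref{VP},
\[
V(\bar aP^4)=\lambda(z_0)P^4P^2,\qquad V(\bar aP^8)=\lambda(z_0)P^4P^4=0 .
\]
By Theorem~\ref{squares}, $\bar aP^8=0$ in $M$, and it suffices to prove that $\bar aP^4\ne0$ in $M$. Suppose the contrary.

Let $e_1,e_2\in E$ lift $[\bar z,\bar a]$ and $[\bar t,\bar a]$. By the Cartan formula and \eqref{same}, both $\partial(e_1P^8)$ and $\partial(e_2P^4)$ are congruent to $[\bar y,\bar a]$ modulo $[I^2,I]$. So $e_1P^8+e_2P^4$ differs from a value of $\rho_0$ by an element of $M_{2c-1}=0$. By Lemma~\ref{rho}(3) and \eqref{VP},
\[
(Ve_1)P^4=(Ve_2)P^2.
\]
The right side is zero, since $Ve_2\in M_{c+2}=0$. The left side pairs with $\eta$ to give $\pr{Ve_1}{\bar x}=1$, by Lemma~\ref{bracket}. This is a contradiction.
\end{proof}

\section{The highest dyadic interval}\label{top}

It remains to prove Theorems~\ref{sparse} and~\ref{zero}. Throughout, $M_2=M_4=0$.

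\begin{lemma}\label{lowest}
Suppose that $M$ has an odd weight between $2^j$ and $2^{j+1}$, and let $n+3$ be the least one. Then $4\mid n$ and $n\ge2^j+4$. The operation $P^3=P^1P^2$ is injective on $M_{n+3}$. Moreover $W_l=0$ for $2^{j+1}<l\le2n+3$, and $N_l\ne0$ for some $l\in[2n-1,2n+3]$.
\end{lemma}

\begin{proof}
Corollary~\ref{gaps} gives $n\ge2^j+4$. If the degree $n+2$ were divisible by $4$, Corollary~\ref{oddcor}(2) would give a smaller odd weight above $2^j$. So $4\mid n$.

Let $0\ne u\in M_{n+3}$. Then $Vu$ has even weight, so $(Vu)Q_1=0$. Proposition~\ref{Qs} gives $uQ_1\ne0$. As $uP^2\in M_{n+1}=0$, we get $uP^3=uQ_1\neq0$. The assertion on $W$ follows from Lemma~\ref{basic}(2). The assertion on $N$ then follows from Corollary~\ref{cones}(1) with $b=uP^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sparse}]
It suffices to prove the assertion for $N$. For then $M$ has no odd weights, and $W=0$ by Lemma~\ref{basic}(2). So suppose that $N_l\ne0$ for some $l$ with $c+4<l<2c$, where $c=2^j$ is chosen as large as possible.

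\emph{Step 1: $M$ has no odd weights above $c$.} Odd weights of $M$ are weights of $N$, so there are none above $2c$. If there were one between $c$ and $2c$, Lemma~\ref{lowest} would give a weight of $N$ in $[2c+7,4c-5]$, contrary to the choice of $c$. Lemma~\ref{basic}(2) now shows that $W$ vanishes above $2c$. Hence
\begin{equation}\label{empty}
M_l=0\qquad\text{for }2c+4<l<4c .
\end{equation}

\emph{Step 2: $M_{c+6}=0$.} The operation $P^2$ is injective on this group, and $M_{c+2}=0$. If the group were nonzero, Corollary~\ref{cones}(1) with $n=c+4$ would contradict \eqref{empty}. Steps 1 and 2 exclude $c=8$, so $c\ge16$.

\emph{Step 3: if $M$ has a weight strictly between $c+8$ and $2c$, then the least such weight $r$ satisfies $M_r=W_r$.} Otherwise take $t\in M_r\setminus W_r$. By Lemma~\ref{onestep} and \eqref{empty}, $tP^{2^i}\ne0$ for some $2^i$ dividing $r$. The weight $n=r-2^i$ is at least $c$, so it is $c$, $c+4$, or $c+8$.
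\begin{itemize}
\item If $n=c$, then $i\ge4$, and \eqref{count} gives $2^i\le(2+i)+4+5$. This is false.
\item If $n=c+4$, then $2^i\le4$, contrary to $r>c+8$.
\item If $n=c+8$, then $1\le i\le3$. For $i=3$, \eqref{count} gives $8\le5$. For $i=1$ and $i=2$, parts (1) and (2) of Corollary~\ref{cones} give a weight of $M$ in $[2c+15,2c+23]$, contrary to \eqref{empty}.
\end{itemize}

\emph{Step 4: conclusion.} The vanishing hypotheses of Proposition~\ref{key} now hold.

Suppose first that $M$ has no odd weight between $c/2$ and $c$. Then $W$ vanishes between $c$ and $2c$. By Step 3 and the choice of $c$, we get $M_{c+8}\ne0$. Proposition~\ref{key} gives $M_{c-1}\ne0$, a contradiction.

Otherwise let $n+3$ be the least odd weight between $c/2$ and $c$, and let $0\ne u\in M_{n+3}$. By Lemma~\ref{lowest} and Step 3, $M_l=0$ for $c+8<l\le2n+3$. By the same lemma, $M$ has a weight in $[2n-1,2n+3]$. Since $4\mid n$ and $n\ge c/2+4$, this forces $n=c/2+4$ and $L_{2n+3}=L_{c+8}$.

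Put $b=uP^1$. By Lemma~\ref{lift} and Corollary~\ref{cones}(1), every linear form on $M_n$ that is nonzero on $bP^2$ is nonzero on the image of $\lambda\colon\I_{c+8}\to M_n$. Hence $bP^2=\lambda(z_0)$ for some $z_0$. The map $\lambda$ vanishes on $2\I_{c+8}+\D_{c+8}+\I_{c+4}$, so $z_0$ has nonzero class in $M_{c+8}$. But Corollary~\ref{oddcor}(1) and the Adem relations give
\[
\lambda(z_0)P^4P^2=bP^2P^4P^2=bP^4P^4=0,
\]
because $bP^4\in M_{c/2+2}=0$. This contradicts Proposition~\ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{zero}]
Suppose $M\ne0$, and let $n$ be its least weight. Since $P^4$ is injective on each $M_{2^j+4}$, we have $n=2^j$ with $j\ge3$. There are no decomposables in weights up to $n+4$. Let $\E'\subset\E$ be the preimage of $\Gamma^2\I_{n+4}$, and let $E'\subset E$ be its mod $2$ counterpart. Then $\E'$ is stable under $\psi$, and its associated graded group is torsion-free and lies in weights divisible by $4$.

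We claim that $P^4$ and $P^8$ commute on $E'$. For $e\in\E'$ of weight at most $r$ put
\[
e'=(\psi-5^r)e,\qquad e''=(\psi-5^{r-4})e',\qquad e'''=(\psi-5^{r-8})e''.
\]
By \eqref{chern}, up to units, $e_{(4)}=e'_{(0)}$ and $2e_{(8)}=e'_{(4)}=e''_{(0)}$. Applied to $e'$, this shows that $\bar eP^4P^8$ is the reduction of $\frac12e'''_{(0)}$. Next write $e''=2f+g$, where $f$ lifts $\bar eP^8$ and $g$ has weight at most $r-12$. Then $e'''_{(0)}\equiv2f'_{(0)}\pmod{16}$, where $f'=(\psi-5^{r-8})f$. So $\bar eP^8P^4$ is also the reduction of $\frac12e'''_{(0)}$, which proves the claim.

On $E'$ the operations $P^{4i}$ satisfy the Adem relations of the $\Sq^i$. The relation $\Sq^{2k+1}=\Sq^{2k}\Sq^1+[\Sq^1,\Sq^2]\Sq^{2k-2}$ therefore gives $P^{n+4}P^4=P^nP^4P^4=0$ on $E'$. If $t\in M_{n+4}$ and $\partial e=t\otimes t$, then $tP^4=eP^{n+4}P^4=0$. Hence $M_{n+4}=0$.

Now $\E'$ has no weights strictly between $n$ and $2n$. Let $e\in\E'$ of weight $2n$ lift $t\otimes t$, where $t\in\I_n$ is nonzero modulo $2$. Then $(\psi-5^{2n})e$ has weight $n$, so $(5^n-5^{2n})2^{-n}e_{(n)}$ is integral. By \eqref{unstable}, $e_{(n)}$ reduces to $\bar t\ne0$. Thus $2^j\le2+j$, which is false for $j\ge3$.
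\end{proof}

\end{document}
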